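# Dynamic (1+ε)Δ-Edge Coloring in Constant Time Against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a $(1+\varepsilon)\Delta$-edge coloring of a fully dynamic graph in $O(\varepsilon^{-3}\log(2/\varepsilon))$ amortized time per update against an *adaptive* adversary, provided $\Delta\ge \mathrm{poly}(1/\varepsilon)\log n$. The previous constant-time algorithms, by Bhattacharya, Costa, Panski and Solomon and by Ghaffari and Peng, assume an oblivious adversary. Against an oblivious adversary, a variant achieves the same bound in expectation for every single update when $\Delta\ge\mathrm{poly}(1/\varepsilon)\log^4 n$. This improves the bound $O(\varepsilon^{-9}\log^4(1/\varepsilon))$ of Bhattacharya et al.

## 1. Introduction

A simple graph on $n$ vertices starts empty and undergoes edge insertions and deletions. Its maximum degree never exceeds a known bound $\Delta<n$. After every update we must store a proper edge coloring with at most $(1+\varepsilon)\Delta$ colors. The *recourse* is the number of color changes.

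An *oblivious* adversary fixes the updates in advance. An *adaptive* adversary chooses each update after seeing the algorithm's entire state and all its past random choices. We use a word RAM that draws uniform random integers in constant time. Arrays, including the table that locates edges, are initialized lazily, so there is no preprocessing.

### Previous results

| Source | Update time | Adversary | Degree needed |
|---|---|---|---|
| Duan, He, Zhang [DHZ] | $O(\varepsilon^{-2}\log^7 n)$ amortized | see below | $\Omega(\varepsilon^{-2}\log^2 n)$ |
| Christiansen [C23] | $O(\varepsilon^{-6}\log^9 n\log^6\Delta)$ | see below | none |
| Bhattacharya et al. [BCPS] | $O(\varepsilon^{-9}\log^4(1/\varepsilon))$ expected | oblivious | $(\log n/\varepsilon^4)^{\Theta(\log(1/\varepsilon)/\varepsilon)}$ |
| Ghaffari, Peng [GP] | $\mathrm{poly}(1/\varepsilon)$ expected | oblivious | $\tilde\Omega(\varepsilon^{-2})$ |
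| Christiansen [C26] | $2^{\tilde O(\sqrt{\log n})}$ amortized, for fixed $\varepsilon$ | adaptive (deterministic) | none |
| Haeupler et al. [HMRST] | $(\Delta\log n)^{O(\log(1/\varepsilon))}$ amortized | adaptive | $\tilde\Omega(\varepsilon^{-2})$ |

The time in [GP] is stated as a polynomial in a parameter $D=O(\varepsilon^{-5})$. Sources differ on whether [DHZ, C23] tolerate an adaptive adversary; compare [C26, §1.1] with [HMRST, Table 1]. On either reading, to our knowledge, no adaptive bound better than polylogarithmic in $n$ was known.

### New results

Let $0<\varepsilon<1$ and $\tau=\varepsilon^{-3}\log(2/\varepsilon)$, and let $C$ be a sufficiently large absolute constant. Our colorings are always proper and always use at most $(1+\varepsilon)\Delta$ colors. Only the cost is random.

**Theorem 1.** There is a dynamic $(1+\varepsilon)\Delta$-edge coloring algorithm with the following guarantees.

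**(a)** Let $\Delta\ge C\varepsilon^{-19}\log n$. Against an adaptive adversary, for every $U$, the first $U$ updates take expected time $O(U\tau)$ and have expected recourse $O(U/\varepsilon)$. Moreover, with probability $1-O(n^{-10})$, for all $U$ simultaneously, the time is $O(U\tau+\log n)$ and the recourse is $O(U/\varepsilon)$.

**(b)** Let $\Delta\ge C\varepsilon^{-20}$. The expected bounds of (a) hold against an oblivious adversary.

**(c)** Let $\Delta\ge C\varepsilon^{-20}$. Against an adaptive adversary, the expected amortized time is $O(\varepsilon^{-22}\log n)$.

**Theorem 2.** Let $\Delta\ge C\varepsilon^{-18}\log^4 n$. Against an oblivious adversary, a $(1+\varepsilon)\Delta$-edge coloring can be maintained so that every single update takes expected time $O(\tau)$.

Theorem 1(a) is the main result. Theorem 2 improves the dynamic theorem of [BCPS] in its own model, in both time and degree range. There are two limitations: our adaptive bounds are amortized, and [GP] covers smaller degrees than we do.

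### Approach

New edges first receive colors from a small spare palette, by the folklore random-trial method described in [BCPS]. After about $\varepsilon\Delta$ updates at a vertex we *refresh* it: all its edges are recolored with colors *borrowed* from pools kept by its neighbors.

One way to handle adaptivity is to encode the adversary's updates, as in [HMRST, AY]. That costs $\Theta(\log n)$ bits per update. We encode only the sequence of refreshed vertices, which costs $\log n$ bits per *refresh*. Once this sequence is fixed, the lifetime of each random choice is known when it is made. Martingale bounds then apply however the edges are chosen.

The adversary can still bias a few pools, and we must stop this bias from spreading. Two exact uniformity properties do so:

- Every borrowed color is uniform in the lender's pool.
- A refreshed vertex admits every color to its own pool with the same probability, whatever its neighbors' pools look like.

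Removing a uniform color from a neighbor's palette, even if the color goes unused, is an idea from the online algorithm of Blikstad, Svensson, Vintan and Wajc [BSVW]. Our rounding step is a truncated, randomized Euler partition, in the spirit of [G, GKPS]. We use the standard Chernoff, Azuma–Hoeffding and McDiarmid inequalities.

## 2. A rounding lemma

A *ticket system* has $m$ nodes, divided into two sides. Each *ticket* is attached either to one node, or to two nodes on opposite sides. Every node has exactly $K=2^\kappa$ tickets.

**Lemma 3.** Let $\ell\ge1$ be an integer. In $O(mK)$ time, every node $x$ can randomly select one of its tickets, $\mathrm{sel}(x)$, so that the following hold.

**(i)** Each $\mathrm{sel}(x)$ is uniform. Let $X$ be a set of nodes. For $x\in X$ let $f_x$ be a function on the tickets of $x$, with values in an interval of length $1$ and with average $\bar f_x$. Then for all real $\lambda$,
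$$\mathbb E\exp\Big(\lambda\sum_{x\in X}\big(f_x(\mathrm{sel}(x))-\bar f_x\big)\Big)\le \exp(\lambda^2\ell|X|/2).$$

**(ii)** Call $x$ *unmatched* if no other node selects $\mathrm{sel}(x)$. Let $\alpha_x$ be the fraction of the tickets of $x$ that are attached only to $x$. Then $x$ is unmatched with probability at most $\alpha_x+\kappa/\ell$. If $X$ is a nonempty side and $\gamma>0$, then
$$\Pr\Big[\#\{\text{unmatched }x\in X\}>\sum_{x\in X}\alpha_x+\frac{m\kappa}{\ell}+\gamma\Big]\le \exp\Big(-\frac{\gamma^2}{2\ell|X|}\Big).$$

*Proof.* For $k=K,K/2,\dots,2$, we reduce the number of tickets at every node from $k$ to $k/2$.

Each node groups its tickets into pairs. Form a multigraph whose vertices are the $mk/2$ pairs and whose edges are the two-ended tickets. It is bipartite with maximum degree at most two, so it consists of paths and even cycles.

In each component with more than $\ell$ pairs, number the edges consecutively and choose a uniform residue modulo $\ell$. *Cut* every ticket whose number has that residue into two one-ended copies. Each ticket is cut with probability at most $1/\ell$. A component with $p>\ell$ pairs gets at most $2p/\ell$ cuts, so there are at most $mk/\ell$ cuts in all. Every resulting piece has at most $2\ell$ pairs.

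By alternation, the tickets of a piece split into two classes, each containing exactly one ticket of every pair. Keep one class, chosen by an independent fair coin. Each ticket of a node survives the round with probability $1/2$, so the final selection is uniform. The round takes $O(mk)$ time.

For (i), let $\Phi$ be the sum over $x\in X$ of the average of $f_x$ on the current tickets of $x$. The coin of a piece containing $p$ pairs from $X$ changes $\Phi$ by $\pm w$, where $|w|\le p/k$. Hence in one round
$$\sum w^2\le \frac{2\ell\cdot |X|k/2}{k^2}=\frac{\ell|X|}{k}.$$
These bounds sum to at most $\ell|X|$ over all rounds. Applying $\cosh(\lambda w)\le e^{\lambda^2w^2/2}$ round by round proves (i).

For (ii), let $f_x$ indicate that a ticket is *currently* one-ended. Initially $\Phi=\sum_{x\in X}\alpha_x$. An unmatched node ends with a one-ended ticket, so the final $\Phi$ bounds the number of unmatched nodes. Cuts increase $\Phi$ by at most $m/\ell$ per round, and the total effect of the coins obeys the moment bound just proved. This gives the tail bound. For a single node, the one-ended fraction grows by at most $1/\ell$ per round in expectation. ∎

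## 3. The algorithm

We assume $\varepsilon\le1/10$ and use at most $(1+11\varepsilon)\Delta$ colors. Rescaling $\varepsilon$ then gives the theorems. Throughout, $\Delta$ is at least a large constant times $\varepsilon^{-18}$. Set
$$\delta=\tfrac1{500},\qquad s=\lceil\varepsilon\Delta\rceil,\qquad q=\Delta+5s\le2\Delta .$$
Let $K$ be the least power of two that is at least $32\varepsilon^{-2}\ln(1/(\delta\varepsilon^3))$. Let
$$\ell=\Big\lceil\frac{\log_2K}{\delta\varepsilon}\Big\rceil,\qquad k_j=\Big\lceil\frac{K(j+1)s}{q}\Big\rceil\quad(0\le j\le\lceil\Delta/s\rceil).$$
Then $k_j\le K$ and $q/K\le s/2$. We often use the crude bounds $K=O(\varepsilon^{-3})$ and $\ell=O(\varepsilon^{-2})$.

There are $q$ *main* colors, forming the set $[q]$, and $5s$ *spare* colors.

### Lives, loans and pools

The refreshes of a vertex divide its history into *lives*. A refresh of $u$ creates at most one *loan* per neighbor $v$, with *borrower* $u$ and *lender* $v$. A loan holds one main color. It stays *active* until the next refresh of $u$ or $v$, **even if the edge $uv$ is deleted**.

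During a life of $v$, some main colors become *open*. The *pool* $P_v$ consists of the open colors not held by an active loan with lender $v$. In the initial life of a vertex, all $q$ colors are open.

**Refresh$(u)$.**

1. Uncolor all edges at $u$ and terminate all active loans involving $u$. If $u$ was the borrower, the loan's color returns to the lender's pool. If $u$ was the lender, call Open on the borrower. Start a new life of $u$, with no open colors.
2. Send a *request* to every neighbor $v$. If $|P_v|\le s$, the edge $uv$ *fails*. Otherwise create a loan with $K$ tickets, labelled by independent uniform colors from $P_v$.
3. Form a ticket system whose two sides are the new loans and the $q$ main colors. Every ticket is attached to its loan. The first $K$ tickets labelled $c$, in a fixed order, are also attached to $c$; any further ones are *loose*. Add *dummy* tickets, attached only to $c$, until $c$ has $K$ tickets. Apply Lemma 3.
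4. Each new loan $b$, with lender $v$, takes the label $c_b$ of its selected ticket as its color, and $c_b$ leaves $P_v$. If $b$ is matched and no edge at $v$ has color $c_b$, color $uv$ with $c_b$. Otherwise $uv$ *fails*. The loan is active in either case.
5. Call Open$(u)$.

The ticket system of step 3, as it was before rounding, is stored for the whole life. A ticket is *idle* if it is a dummy or its loan has been terminated.

**Open$(v)$.** Let $a$ be the number of active loans with borrower $v$. Each color $c$ discards tickets in the stored system of $v$ until it has $k_{\lceil a/s\rceil}$ left. It discards idle tickets whenever it can. Ties are broken by a fixed rule that **ignores the selections**. If $c$ discards the ticket $\mathrm{sel}(c)$, then $c$ becomes open and enters $P_v$.

### Updates and scheduling

An inserted edge starts uncolored. A deleted edge is removed without changing any loan or pool.

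The *dirt* of a vertex is the number of updates and failures of its edges during its current life. After each update and each refresh, we append to a FIFO queue every vertex not already in it that has dirt at least $s$, or has received at least $4\Delta$ requests in its current life. Simultaneous additions are ordered by identifier. We remove and refresh vertices until the queue is empty.

Finally, each uncolored edge tries uniform spare colors until it finds one that is free at both endpoints.

**Lemma 4.**

(i) A life receives at most $L:=5\Delta$ requests.

(ii) A vertex is involved in at most $\Delta+s$ active loans.

(iii) The coloring is proper, and each spare-color trial succeeds with probability at least $1/5$.

(iv) Apart from spare-color trials, $U$ updates with $R$ refreshes take $O(U+R\Delta K)$ time. The recourse and the number of spare colorings are $O(U+R\Delta)$.

*Proof.* (i) A vertex has received at most $4\Delta$ requests when it joins the queue. While it waits, the graph is unchanged and each neighbor is refreshed at most once.

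(ii) Each edge has at most one active loan, and at most $s$ edges at a vertex are deleted during one life.

(iii) Matched loans of one refresh have distinct colors, and step 4 checks the other endpoint. When the queue is empty, each edge at $v$ without a main color was inserted or failed during the current life of $v$. There are fewer than $s$ such edges.

(iv) Store pools as arrays with position indices, and store a table of used colors at each vertex. Keep the remaining tickets of each color in two linked lists, idle and non-idle. Terminating a loan then costs $O(K)$. Steps 2–4 cost $O(qK)$, and so do all calls to Open in one life together. ∎

## 4. Analysis for a fixed plan

A *plan* of length $R$ and width $N\ge2$ is a sequence of vertices $u_1,\dots,u_R$ together with vertex sets $T_1,\dots,T_R$, each of size at most $N$. An execution *follows* the plan if, for every $r\le R$, its $r$-th refresh exists, is a refresh of $u_r$, and occurs when all neighbors of $u_r$ lie in $T_r$.

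**Proposition 5.** There are absolute constants $C_0,c_0>0$ with the following property. Suppose $\Delta\ge C_0\varepsilon^{-19}\log N$. For every adaptive adversary and every plan of length $R$ and width $N$,
$$\Pr\big[\text{the plan is followed, and the first $R$ refreshes have at least $sR/8$ failures}\big]\le e^{-c_0\varepsilon^{19}\Delta R}.$$

Fix the adversary and the plan. Stop the execution after refresh $R$, or just before the first refresh that disagrees with the plan. We never condition on the plan being followed. Let $\mathcal F_r$ be the history up to the moment when refresh $r$ is about to draw its labels. It determines which loans are created and their lenders' pools.

### 4.1 What the plan determines

Suppose refresh $r$ creates $d$ loans. Order them by the next occurrence of their lender in the plan. Lenders that never occur again come last, in order of identifier. During this life of $u_r$, its borrowed loans are terminated in this order. Therefore:

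> **(P)** Given $\mathcal F_r$ and the labels drawn in refresh $r$, the plan determines which tickets have been discarded at every later point of this life. These sets do not depend on the selections, and at each point they have the same size for all colors.

For $1\le j\le\lceil d/s\rceil$, let $A_j$ consist of the last $\min(js,d)$ loans in the order. There are at most $2/\varepsilon$ values of $j$. A color $c$ is *irregular* for this life if, for some $j$, the loans in $A_j$ have more than $k_j$ tickets labelled $c$. Otherwise it is *regular*. In an initial life all colors are regular.

**Lemma 6.** If $c\in P_v$ is regular for the current life of $v$, then no edge at $v$ has color $c$.

*Proof.* Such an edge would have an active loan of color $c$. If $v$ were its lender, then $c\notin P_v$. So $v$ is its borrower and the loan is matched. Hence $\mathrm{sel}(c)$ is a non-idle ticket in the system of $v$.

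Whenever Open$(v)$ runs with $j=\lceil a/s\rceil$, the active borrowed loans lie in $A_j$, or there are none. So $c$ has at most $k_j$ non-idle tickets, and it never discards one. Thus $c$ is not open, a contradiction. ∎

For a loan $b$, let $p_b$ be the uniform distribution on the pool from which its labels are drawn.

**Lemma 7.** Condition on $\mathcal F_r$. Fix some loans $b$ of refresh $r$, and for each a function $g_b$ on $[q]$. Optionally, also give every color $c$ a function $f_c$ on its tickets; these may depend on the labels but must satisfy $\sum_c\bar f_c=0$. Suppose there are $m$ functions in all, each with values in an interval of length $1$. Then
$$Z=\sum_b\big(g_b(c_b)-\mathbb E_{p_b}g_b\big)+\sum_cf_c(\mathrm{sel}(c))$$
satisfies $\mathbb E[e^{\lambda Z}\mid\mathcal F_r]\le e^{\lambda^2\ell m}$ for all real $\lambda$.

*Proof.* Let $\bar g_b$ be the average of $g_b$ over the $K$ labels of $b$. Given the labels, Lemma 3(i) bounds the expectation by
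$$\exp\Big(\lambda\sum_b(\bar g_b-\mathbb E_{p_b}g_b)\Big)\,e^{\lambda^2\ell m/2}.$$
The labels are independent, so Hoeffding's lemma bounds the mean of the first factor by $e^{\lambda^2m/(8K)}$. ∎

### 4.2 Refreshes with few biased lenders succeed

Put $\eta=\delta\varepsilon^4$. For $S\subseteq[q]$ define
$$\varphi_S(c)=\mathbf 1[c\in S]-|S|/q,\qquad z_b(S)=\mathbb E_{p_b}\varphi_S .$$
A refresh is *skewed* if, for some $S$, at least $\eta\Delta$ of its loans have $|z_b(S)|>\eta$. Whether refresh $r$ is skewed is determined by $\mathcal F_r$.

We define *good* lives recursively. Initial lives are good. Any other life is good if the refresh that starts it is not skewed and satisfies the following conditions.

- **(G1)** At most $21\delta\varepsilon^2\Delta$ colors are irregular.
- **(G2)** For each $0\le j\le\lceil d/s\rceil$, at least $q(1-k_j/K)-s/2$ colors are open once $k_j$ tickets per color remain, when loans are terminated in the order of §4.1.
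- **(G3)** At most $22\delta\varepsilon\Delta$ of its loans are unmatched.
- **(G4)** At most $22\delta\varepsilon\Delta$ of its loans come from a good life and receive a color that is irregular for that life.

Since the plan is fixed, these conditions are decided by the end of the refresh. A refresh is *unlucky* if it is not skewed but violates one of them.

**Lemma 8.** A request to a good life always creates a loan. The edge fails only if this loan is unmatched or its color is irregular for the lender.

*Proof.* Suppose the lender has $a$ active borrowed loans, and let $j=\lceil a/s\rceil$. By (G2), the number of its open colors is at least
$$q-(j+1)s-q/K-s/2>q-a-3s .$$
This also holds in an initial life. By Lemma 4(ii), it has at most $\Delta+s-a$ colors on loan to others. So its pool has more than $q-\Delta-4s=s$ colors. The second statement follows from Lemma 6. ∎

**Lemma 9.** Condition on $\mathcal F_r$, and suppose refresh $r$ is not skewed. It is unlucky with probability at most $e^{-\Omega(\varepsilon^7\Delta)}$. Each of its requests to a good life fails with probability at most $39\delta\varepsilon$.

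*Proof.* Let
$$S_j=\Big\{c:\sum_{b\in A_j}p_b(c)>(j+\tfrac12)s/q\Big\}.$$
Since $|A_j|\le js$ and the refresh is not skewed,
$$\frac{s|S_j|}{2q}\le\sum_{b\in A_j}z_b(S_j)\le2\eta\Delta .$$
So $|S_j|\le8\eta\Delta/\varepsilon$. Call the colors in $\bigcup_jS_j$ *heavy*. There are at most $16\delta\varepsilon^2\Delta$ of them.

Fix a color $c$ that is not heavy, and fix $j$. The number of tickets of $A_j$ labelled $c$ is a sum of independent indicators with mean $\mu\le K(j+\frac12)s/q$. Put $\gamma=Ks/(2q)\ge\varepsilon K/4$, so that $\mu+\gamma\le k_j\le K$. By the Chernoff bound, this number is at least $k_j$ with probability at most
$$\exp\Big(-\frac{\gamma^2}{2(\mu+\gamma)}\Big)\le e^{-\varepsilon^2K/32}\le\delta\varepsilon^3. \tag{1}$$

*(G1).* The expected number of irregular colors is at most
$$16\delta\varepsilon^2\Delta+q(2/\varepsilon)\delta\varepsilon^3\le20\delta\varepsilon^2\Delta.$$
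Changing one of the at most $K\Delta$ labels changes this number by at most one. By McDiarmid's inequality, (G1) fails with probability at most $\exp(-2\delta^2\varepsilon^4\Delta/K)$.

*(G2).* Given the labels, (P) lets us apply Lemma 3(i) with $f_c$ the indicator of the discarded tickets of $c$. Here $\bar f_c=1-k_j/K$. For each $j$, the failure probability is at most $\exp(-s^2/(8\ell q))$.

*(G3).* A pool that lends has more than $s$ colors, so a ticket has a heavy label with probability at most $16\delta\varepsilon$. A ticket is loose only if $K$ other tickets have its label. For a label that is not heavy, this has probability at most $\delta\varepsilon^3$, by (1) with the largest $j$. So each ticket is loose with probability at most $17\delta\varepsilon$.

Changing one label changes the number of loose tickets by at most one. Hence this number is at most $18\delta\varepsilon K\Delta$, except with probability $\exp(-2\delta^2\varepsilon^2K\Delta)$. In that case apply Lemma 3(ii) to the loans, with $m\le3\Delta$, $\kappa/\ell\le\delta\varepsilon$ and deviation $\delta\varepsilon\Delta$. It gives (G3), except with probability $\exp(-\delta^2\varepsilon^2\Delta/(2\ell))$.

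*(G4).* The color of a loan is uniform in the lender's pool. For a good lender it is irregular with probability at most $21\delta\varepsilon$, by the lender's (G1). By Lemma 7, (G4) fails with probability at most $\exp(-\delta^2\varepsilon^2\Delta/(4\ell))$.

Summing these $O(1/\varepsilon)$ probabilities proves the first statement. For the second, Lemma 3(ii) shows that a given loan is unmatched with probability at most $17\delta\varepsilon+\delta\varepsilon$. Add $21\delta\varepsilon$ for an irregular color, and apply Lemma 8. ∎

### 4.3 Skewed refreshes are rare

In this subsection we use only two facts about $L$: that $L\ge s$, and that each life receives at most $L$ requests. Put
$$\theta=\frac{\eta s^2}{3L},\qquad \Gamma=\frac{\theta^2}{4\ell(q+L)} .$$
For $L=5\Delta$ we have $\Gamma=\Omega(\varepsilon^{14}\Delta)$.

For a loan $b$ with lender $v$, define its *noise*
$$\nu_b(S)=\sum_{c\text{ open at }v}\varphi_S(c)\;-\sum_{b'\text{ active with lender }v}\big(\varphi_S(c_{b'})-z_{b'}(S)\big), \tag{2}$$
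evaluated just before $b$ is created. The next lemma is deterministic. It says that a pool can become biased only through the noise of its own life.

**Lemma 10.** If $|z_b(S)|>\eta$, then some loan $b'$ lent by the same life, no later than $b$, has $|\nu_{b'}(S)|>\theta$.

*Proof.* Suppose not, and omit $S$ from the notation. Follow the pool $P$ of this life until $b$ is created. From the first loan on, $|P|\ge s$. Define
$$y=-\frac1{|P|}\sum_{b'\text{ active, lent by this life}}z_{b'},$$
with $y=0$ before the first loan. Let $Y$ be the largest value of $|y|$ so far.

The pool consists of the open colors minus the colors on loan. So (2) shows that, just before a loan $b'$ is created,
$$z_{b'}=y+\nu_{b'}/|P|,\qquad\text{and hence}\qquad |z_{b'}|\le Y+\theta/s . \tag{3}$$
Three events change $y$. In each, $|P|$ denotes the size before the event.

- Opening a color does not increase $|y|$.
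- Creating a loan $b'$ changes $y$ to $\dfrac{|P|y-z_{b'}}{|P|-1}=y-\dfrac{\nu_{b'}}{|P|(|P|-1)}$.
- Terminating a loan $b'$ changes $y$ to $\dfrac{|P|y+z_{b'}}{|P|+1}$.

By (3), each event of the last two kinds increases $Y$ by at most $\theta/s^2$. There are at most $2L$ such events. So (3) gives $|z_b|\le2L\theta/s^2+\theta/s\le\eta$, a contradiction. ∎

A pair $(v,r)$ names the loan, if any, that refresh $r$ takes from $v$. The plan determines the life to which the pair belongs: it is the one started by the last occurrence of $v$ before position $r$, or the initial life if there is none.

**Lemma 11.** Fix pairs $(v_i,r_i)$, for $1\le i\le h$, that belong to distinct lives. Fix sets $S_i\subseteq[q]$ and signs $\sigma_i\in\{\pm1\}$. The probability that every pair names a loan $b_i$ with $\sigma_i\nu_{b_i}(S_i)>\theta$ is at most $e^{-\Gamma h}$.

*Proof.* We assign each term of (2) to the refresh that generates its randomness. Let $Z_t$ be the sum of the following terms, and let $m_t$ be their number.

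- Suppose refresh $t$ starts the $i$-th life. For every color $c$, include $\sigma_i\varphi_{S_i}(c)\,\mathbf 1[\mathrm{sel}(c)\in D_c]$. Here $D_c$ is the set of tickets of $c$ that, according to the plan, are discarded before step 2 of refresh $r_i$.
- Suppose $t<r_i$, refresh $t$ takes a loan $b$ from the $i$-th life, and $u_t\notin\{u_{t+1},\dots,u_{r_i}\}$. Include $-\sigma_i\big(\varphi_{S_i}(c_b)-z_b(S_i)\big)$.

If refresh $t$ is not executed, put $Z_t=m_t=0$.

The lives are distinct, so each node of the ticket system carries at most one term. The history $\mathcal F_t$ determines which nodes carry terms. By (P), the sets $D_c$ are determined once the labels are drawn, and they have equal sizes. Since $\sum_c\varphi_{S_i}(c)=0$, the averages of the color terms sum to zero. Lemma 7 therefore gives
$$\mathbb E\big[e^{\lambda Z_t-\lambda^2\ell m_t}\mid\mathcal F_t\big]\le1,\qquad\text{and so}\qquad \mathbb E\exp\Big(\lambda\sum_tZ_t-\lambda^2\ell\sum_tm_t\Big)\le1 .$$

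We always have $\sum_tm_t\le h(q+L)$. On the event in the lemma, the second rule lists exactly the loans of the $i$-th life that are active when $b_i$ is created. For an initial life, the first sum in (2) is zero. Hence on this event
$$\sum_tZ_t=\sum_i\sigma_i\nu_{b_i}(S_i)>h\theta .$$
Markov's inequality with $\lambda=\theta/(2\ell(q+L))$ finishes the proof. ∎

**Lemma 12.** For every real $x>0$,
$$\Pr[\text{at least $x$ refreshes are skewed}]\le\sum_{h\ge x\eta\Delta/(2L)}\Big(2^{1+4/\eta}\,(eNR/h)^2\,e^{-\Gamma}\Big)^h .$$

*Proof.* Let $M=\lceil\eta\Delta/2\rceil$. Scan the skewed refreshes in order. For each, choose a set $S$ witnessing that it is skewed, and consider the lives that lent it a loan with $|z_b(S)|>\eta$. If at least $M$ of these lives are unmarked, mark exactly $M$ of them and associate $S$ with them.

Let $h$ be the final number of marked lives. Every skewed refresh has borrowed from at least $\eta\Delta/2$ marked lives, and a life lends at most $L$ times. So if at least $x$ refreshes are skewed, then $h\ge x\eta\Delta/(2L)$.

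By Lemma 10, each marked life lent a loan whose noise, for the associated set, exceeds $\theta$ in absolute value. Record the following data.

- The $h$ pairs $(v,r)$ at which lives were marked. Since $v\in T_r$, there are at most $\binom{NR}{h}$ choices.
- One set $S$ for each of the $h/M$ refreshes that marked lives. There are at most $2^{qh/M}\le2^{4h/\eta}$ choices.
- The $h$ pairs naming the noisy loans, and the signs of their noises. There are at most $\binom{NR}{h}2^h$ choices.

The plan identifies the life of each pair, so the data determine the set associated with each noisy loan. For fixed data, Lemma 11 bounds the probability by $e^{-\Gamma h}$. Take a union bound, using $\binom{NR}{h}\le(eNR/h)^h$. ∎

### 4.4 Proof of Proposition 5

Apply Lemma 12 with $x=\delta\varepsilon R$. The sum is over $h\ge\delta^2\varepsilon^5R/10$, so
$$\ln\big(2^{1+4/\eta}(eNR/h)^2\big)=O(\varepsilon^{-4}+\log N)\le\Gamma/2$$
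when $C_0$ is large. Hence at least $\delta\varepsilon R$ refreshes are skewed with probability at most $e^{-\Omega(\varepsilon^{19}\Delta R)}$.

By Lemma 9 and a union bound over subsets of $\{1,\dots,R\}$, at least $\delta\varepsilon R$ refreshes are unlucky with probability at most $2^Re^{-\Omega(\varepsilon^8\Delta R)}$.

Suppose neither event occurs. Then at most $2\delta\varepsilon R$ lives are not good, and each sends or receives at most $6\Delta$ requests in total. By Lemma 8, (G3) and (G4), at most $44\delta\varepsilon\Delta$ requests from any one good life to good lives fail. The total number of failures is therefore at most
$$(12+44)\,\delta\varepsilon\Delta R<sR/8 .\qquad\blacksquare$$

## 5. Proof of Theorem 1

Let $\rho(U)$ be the number of refreshes during the first $U$ updates. Let $E_R$ be the event that $\rho(\lfloor sR/4\rfloor)\ge R$.

**On $E_R$, the first $R$ refreshes have at least $sR/8$ failures.** Indeed, each of these refreshes ends a life that has dirt at least $s$ or has received at least $4\Delta$ requests. At most $\Delta R$ requests have been sent, so at most $R/4$ lives are of the second kind. Each update or failure creates two units of dirt. If there are $F$ failures, then $2(sR/4)+2F\ge3sR/4$, which gives $F\ge sR/8$.

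So we can bound $\Pr[E_R]$ by Proposition 5 and a union bound over plans.

Note also that $\rho(U)=0$ for $U<s$, and that $\rho(U)\ge R\ge4U/s$ implies $E_R$. Therefore
$$\sum_{R\ge1}\Pr[E_R]\le1\quad\Longrightarrow\quad \mathbb E\rho(U)\le5U/s\ \text{ for all }U. \tag{4}$$
By Lemma 4, this conclusion gives expected time $O(UK/\varepsilon)=O(U\tau)$ and expected recourse $O(U/\varepsilon)$.

**Part (a).** Let every $T_r$ be the whole vertex set. There are $n^R$ such plans, each of width $n$, and every execution with $R$ refreshes follows one. For large $C$,
$$\Pr[E_R]\le n^Re^{-c_0\varepsilon^{19}\Delta R}\le n^{-11R}.$$
So (4) applies. Moreover, with probability $1-O(n^{-10})$ no $E_R$ occurs, and then $\rho(U)\le4U/s$ for all $U$.

Each spare-color trial succeeds with conditional probability at least $1/5$. So the first $k$ spare colorings need more than $10k+C\log n$ trials with probability at most $e^{-\Omega(k)}n^{-10}$. Summing over $k$ gives the high-probability time bound.

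**Part (b).** Fix the update sequence. After an update, only its two endpoints can join the queue. After a refresh, only the refreshed vertex and its neighbors can join. For each such opportunity, in order, record one bit saying whether the vertex joined. Stop after $R$ ones.

On $E_R$ the string has length at most $sR/2+(\Delta+1)R\le3\Delta R$; pad it with zeros to that length. From the string and the update sequence we can simulate the queue. This recovers the first $R$ refreshed vertices and their neighborhoods at those times. So at most $\binom{3\Delta R}{R}\le(3e\Delta)^R$ plans of width $\Delta$ cover $E_R$.

For large $C$, the hypothesis $\Delta\ge C\varepsilon^{-20}$ makes $\varepsilon^{19}\Delta/\log\Delta$ larger than any required constant. Proposition 5 gives $\Pr[E_R]\le e^{-c_0\varepsilon^{19}\Delta R/2}$, so (4) applies.

**Part (c).** There are at most $n^{2U}$ sequences of $U$ updates. Take the plans of part (b) for all of them. For $R\ge4U/s$ we obtain
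$$\Pr[\rho(U)\ge R]\le n^{2U}e^{-c_0\varepsilon^{19}\Delta R/2}.$$
Since $\rho(U)=0$ for $U<s$, it follows that $\mathbb E\rho(U)=O(U\varepsilon^{-19}\log n/\Delta)$. Each refresh costs $O(\Delta K)=O(\Delta\varepsilon^{-3})$. ∎

## 6. Proof of Theorem 2

First consider a fixed sequence of at most $2n^2$ updates. Keep Refresh and Open, but replace the rule for joining the queue by two random rules.

- Each vertex $v$ chooses a uniform residue modulo $s$. It joins the queue after every update at $v$ whose index, among all updates at $v$, has that residue.
- Each request independently makes its recipient join the queue with probability $1/(2\Delta)$, unless it is already there.

An update directly causes at most $2/s$ refreshes in expectation, and each refresh causes at most $1/2$ more. So every update causes at most $4/s$ refreshes in expectation.

We must also account for when the work of Open is done, since Lemma 4 bounds only its total over a life. Each color has $k_j-k_{j-1}=O(\varepsilon K)$ discards when $\lceil a/s\rceil$ drops from $j$ to $j-1$. We time this work as follows. At its refresh, a vertex draws a uniform offset $o\in\{0,\dots,s-1\}$, and Open uses $j=\lceil(a+o)/s\rceil$ in place of $\lceil a/s\rceil$. The refresh schedule is independent of these offsets, and $a$ is independent of the offset of its own life. Given the schedule, a loan termination therefore triggers discards with probability at most $1/s$, at cost $O(\varepsilon Kq)$. This is $O(K)$ in expectation, and a refresh terminates at most $2\Delta$ loans. Hence every update takes expected time $O(\Delta K/s)=O(\tau)$, apart from spare colorings.

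To accommodate the offset, take $q=\Delta+6s$ and include $o$ in $\mathcal F_r$. Let $j$ range up to $\lceil(d+o)/s\rceil$, and let $A_j$ be the last $\min(js,d)$ loans as before. Condition (G2) is required for the values of $j$ that can occur. We still have $q\le2\Delta$, $k_j\le K$, at most $2/\varepsilon$ values of $j$, and $a\le js$. The only change in §4 is that $(j+1)s<a+3s$ in Lemma 8, which the extra $s$ colors absorb. We now use at most $(1+12\varepsilon)\Delta$ colors.

It remains to show that, with high probability, every vertex always has at most $2s$ edges without a main color between updates. Each spare-color trial then succeeds with probability at least $1/5$.

**The schedule.** A life still sees at most $s$ updates, so Lemma 4(ii) holds. By Markov's inequality there are at most $n^{13}$ refreshes, except with probability $O(n^{-10})$. Put $L=\Delta+\lceil60\Delta\ln n\rceil$. A vertex in the queue receives at most $\Delta$ further requests. So a given life receives more than $L$ requests with probability at most $n^{-30}$.

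Condition on a schedule with at most $n^{13}$ refreshes and at most $L$ requests per life. The schedule is independent of the randomness inside Refresh. It is therefore a plan of width $n$ that is followed with certainty, and Lemmas 6–12 apply with this $L$.

**All lives are good.** Now $\Gamma=\Omega(\varepsilon^{14}\Delta/\log^3n)=\Omega(C\varepsilon^{-4}\log n)$. By Lemma 12 with $x=1$, no refresh is skewed, except with probability $O(n^{-10})$. By Lemma 9 the same holds for unlucky refreshes.

**Edges without a main color.** Fix a vertex $v$ and a time between updates. An edge at $v$ without a main color is of one of three kinds.

1. It was inserted after the last refresh of either endpoint. There are at most $s$ such edges.
2. It was last processed, and failed, in the last refresh of $v$. If all lives are good, there are at most $44\delta\varepsilon\Delta\le s/2$ such edges.
3. It was last processed, and failed, in a refresh of its other endpoint.

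The schedule determines at most $\Delta$ candidate requests for the third kind, and they lie in distinct refreshes. For each, consider the event that its refresh is not skewed, the life of $v$ is good, and the request fails. By Lemma 9, this event has conditional probability at most $39\delta\varepsilon<\varepsilon/10$ given the past. By Azuma's inequality, more than $s/2$ of these events occur with probability $e^{-\Omega(\varepsilon^2\Delta)}$.

A union bound over vertices and times gives the bound $2s$ throughout, except with probability $O(n^{-10})$. If the bound is ever violated, we recompute a $(\Delta+1)$-edge coloring from scratch after this and each remaining update, in $O(n^3)$ time [MG]. This adds $O(1)$ to the expected cost of an update.

**Longer sequences.** Restart every $n^2$ updates, with a uniformly random phase, by inserting the current edges into a fresh instance. Each instance receives at most $2n^2$ updates. A given update triggers a restart with probability $n^{-2}$, and a restart takes expected time $O(n^2\tau)$. ∎
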